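\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\pr}{\mathrm{pr}}
\newcommand{\sgn}{\mathrm{sgn}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]

\begin{document}
\title{Finitely dependent maximal matchings with range polylogarithmic in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\small
We construct, on every graph of maximum degree $\Delta$, a random maximal matching whose law is non-signaling and finitely dependent with locality $O(\log^{3}\Delta)$. The matching is maximal with probability one, and the locality does not depend on the size of the graph. The best previous bound was $O(\Delta)$. Together with the known lower bound $\Omega(\log\Delta/\log\log\Delta)$, this determines the non-signaling locality of maximal matching up to a polynomial, and shows that the linear lower bound for classical distributed algorithms fails for non-signaling laws. The construction counts the executions of an asynchronous protocol with signs. This satisfies all the marginal constraints exactly, and a cluster expansion then removes the negative weights.
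\end{abstract}

\section{Introduction}\label{SEC:intro}
A random labelling of the vertices of a graph is \emph{finitely dependent} if the labels of any two sufficiently distant sets of vertices are independent. A family of such laws, one for each graph, is \emph{non-signaling} if the marginal law of a set of vertices depends only on the part of the graph near that set; see \citet{gkm} and \citet{akbari}. The output of a distributed algorithm that runs for $r$ synchronous rounds has both properties at a scale of order $r$, whether the processors are classical or quantum. For this reason, a standard way to bound the running time of quantum algorithms from below is to show that no such family of laws exists. The converse fails: \citet{hl} found a stationary $1$-dependent proper colouring of the integers, although no classical algorithm with a bounded number of rounds produces one.

For maximal matching in graphs with $n$ vertices and maximum degree $\Delta$, the classical situation is well understood. \citet{pr} gave an algorithm with $O(\Delta+\log^{*}n)$ rounds, and \citet{bbhors} proved that randomized algorithms need $\Omega(\min\{\Delta,\log\log n/\log\log\log n\})$ rounds. Finitely dependent colourings remove the term $\log^{*}n$ \citep{akbari}, which leaves a non-signaling law of locality $O(\Delta)$. \citet{fls} recently reached the same bound with a quantum algorithm, and their Problem~2 asks whether $o(\Delta)$ rounds are possible. The proof of the linear lower bound uses round elimination, which in general does not apply beyond classical algorithms \citep{ghz}. The only lower bound in terms of $\Delta$ known for non-signaling laws is $\Omega(\log\Delta/\log\log\Delta)$ \citep{kmw,lp}. Hence there is an exponential gap, and it has not been known whether the linear cost of maximal matching is already forced by the marginal constraints. The following example shows where the difficulty lies.

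\begin{exmp}[\emph{Competing proposals}]\label{EXA:proposals}
In a bipartite graph with sides $A$ and $B$, let every unmatched vertex of $A$ repeatedly propose to a neighbour, and let every unmatched vertex of $B$ accept one of the proposals it receives. If the neighbours are tried in a fixed order, the matching is maximal after $\Delta$ proposals. Random proposals make progress much faster \citep{ii,beps}. After $O(\log\Delta)$ of them, a given vertex of large degree is very likely to be matched or to have lost a constant fraction of its neighbours. However, a sufficiently large graph will contain arbitrarily large regions in which every vertex is unlucky. Repairing such a region appears to require coordination over a long distance, so a small failure probability is not enough for a bound that is free of $n$.
\end{exmp}

We close the exponential gap by constructing a non-signaling and finitely dependent law of locality $O(\log^{3}\Delta)$ that is supported on maximal matchings (Theorem~\ref{THM:main}). It follows that no argument based on these two properties can give a negative answer to the question of \citet{fls} on matchings. We do not give a quantum algorithm, and that question itself remains open.

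The marginal constraints are polynomial equations in the probabilities, and they make sense when some of the probabilities are negative. We first solve them in this relaxed form, by a general method that turns a wait-free asynchronous protocol into a signed law. The locality of this law does not depend on how long the protocol runs. We then use the signed law only to repair the unlucky regions of Example~\ref{EXA:proposals}. Each repaired matching can also arise without any repair, with much larger weight, and we deduce that the total weight of every matching is nonnegative.

Section~\ref{SEC:background} fixes the notation and recalls two colouring results. Section~\ref{SEC:protocols} describes the passage from protocols to signed laws, and Section~\ref{SEC:matching} states the main theorem and the steps that lead to it. Section~\ref{SEC:applications} gives two applications, and Section~\ref{SEC:discussion} lists what remains open. All proofs are collected in Appendix~\ref{APP}.

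\section{Local laws on graphs}\label{SEC:background}
\subsection{Non-signaling and marginal independence}
Graphs are simple, have maximum degree at most $\Delta\geq 2$, and are finite except in Section~\ref{SUB:infinite}. For a set $S$ of vertices, $S^{+r}$ is the set of vertices within distance $r$ of $S$. All implied constants are absolute. We describe a random matching by the variables $Y_{v}$, where $Y_{v}$ is the partner of $v$, or a special symbol if $v$ is unmatched.

\begin{defn}\label{DEF:local}
A family of laws for $(Y_{v})$, one for each graph, has \emph{locality} $r$ if
\begin{itemize}
\item[(L1)] the marginal law of $Y_{S}$ is determined, up to isomorphism, by the subgraph induced by $S^{+r}$ with $S$ distinguished;
\item[(L2)] whenever $S$ and $S'$ are at distance greater than $2r$, the marginal law of $Y_{S\cup S'}$ is the product of those of $Y_{S}$ and $Y_{S'}$.
\end{itemize}
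\end{defn}
Up to the convention for the radius, (L1) defines the non-signaling model, and the two conditions together define the \emph{bounded-dependence} model of \citet{akbari}. In statistical terms, (L2) is the connected set Markov property for the bi-directed graph that joins the vertices at distance at most $2r$ \citep{richardson,dr}.

\subsection{Signed rules}
An \emph{instance} is a graph with a linear order on its vertices and a label, from a countable set, at each vertex. The order serves only to break ties. It also lets a vertex name a neighbour by its position in the list of neighbours, and name other nearby vertices by sequences of such positions.

A \emph{signed rule} assigns to each instance of a given class a real function $P$ on the output labellings, with $\sum_{y}P(y)=1$ and with finite \emph{norm} $\sum_{y}|P(y)|$. Marginals are defined by summation. Locality is defined by (L1) and (L2), where isomorphisms now preserve the order and the input labels. In particular, a local rule on a disjoint union of instances is the product of the rules on the parts. A classical randomized algorithm with $r$ rounds is a nonnegative rule of locality $r$.

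\begin{lem}\label{LEM:compose}
Apply a signed rule of locality $r$ and norm at most $c$, add its output to the input labels, and then apply a signed rule of locality $r'$ whose norm is at most $c'$ on all the resulting instances. The combined rule has locality $r+r'$ and norm at most $cc'$.
\end{lem}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

We often apply a rule to a subgraph whose vertices, edges and labels are determined within a bounded distance. Distances in a subgraph are at least those in the whole graph, so this increases the locality only by an additive constant.

\subsection{Two colouring results}
\citet[Theorem~1]{hl} proved that there is a stationary process $(X_{i})_{i\in\mathbb{Z}}$ with four values such that $X_{i}\neq X_{i+1}$ almost surely and $(X_{j})_{j<i}$ is independent of $(X_{j})_{j>i}$, for every $i$. Decomposing a graph into paths, as in \citet{timar} and \citet{akbari}, gives the next statement.

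\begin{lem}\label{LEM:colour}
A nonnegative rule of locality $2$ colours every instance with at most $4^{\Delta^{4}}$ colours, so that distinct vertices at distance at most $2$ have different colours.
\end{lem}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

We call an instance \emph{coloured} if its labels include such a colouring. The second result is the defective colouring of \citet{kuhn}, which builds on \citet{linial}, in the weighted form of \citet{ks}. We include its short proof.

\begin{lem}\label{LEM:defective}
Let a graph have nonnegative edge weights and a proper colouring with $p$ colours, and let $0<\varepsilon\leq 1$. A deterministic algorithm with $O(\log^{*}p)$ rounds partitions the vertices into at most $(56/\varepsilon)^{2}$ classes so that, at each vertex, the edges inside its class carry at most a fraction $\varepsilon$ of the incident weight.
\end{lem}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

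\section{Signed rules from asynchronous protocols}\label{SEC:protocols}
In this section we use a version, on a graph, of the immediate snapshot model of \citet{bg}. Let $\Gamma$ be a graph on $n\geq1$ \emph{processes}, whose closed neighbourhoods have at most $d$ elements. A \emph{protocol} gives each process a program and a private random seed, the seeds being independent. In one \emph{step} a process first \emph{posts} a message, determined by its seed and its earlier reads. It then \emph{reads} the lists of messages posted so far by itself and by each of its neighbours in $\Gamma$. After the read it may halt with an output.

A \emph{schedule} is a finite sequence of nonempty sets of processes, called \emph{blocks}. In each block, all the members that have not halted post, and then they all read. The $i$th appearance of $v$ in the schedule is the step $(v,i)$, and this step is \emph{executed} if $v$ has not halted before it. The \emph{sign} of a schedule with $s$ steps and $k$ blocks is $(-1)^{s-k}$.

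An \emph{$N$-schedule} is a schedule in which every process appears exactly $N$ times. A process that has not halted at its end is given the output $\dagger$. We set
\begin{equation}\label{EQN:QN}
Q_{N}(y)=\sum_{\sigma}\sgn(\sigma)\,\pr(\text{the output vector under $\sigma$ is $y$}),
\end{equation}
where the sum is over all $N$-schedules and the probability refers to the seeds.

\begin{exmp}[\emph{Competing proposals cont.}]
Two processes post a proposal to the same vertex. Each withdraws if it reads the proposal of the other, and keeps its proposal otherwise. The three $1$-schedules give weight $1$ to (keep, withdraw), weight $1$ to (withdraw, keep) and weight $-1$ to (withdraw, withdraw). The two proposals are never both kept. Nevertheless, the marginal law of each process gives weight $1$ to keeping, just as if the other process were absent.
\end{exmp}

The cancellation in this example is general. It expresses the fact that immediate snapshot executions form an oriented pseudomanifold, which is the basis of counting proofs of impossibility in asynchronous computing \citep{ar,ap}. To use it for a construction we need to control the norm.

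\begin{defn}
A protocol is \emph{$c$-quick} if, for every schedule, the probability that all its steps are executed is at most $(34d)^{cn-s}$, where $s$ is the number of steps.
\end{defn}

\begin{thm}\label{THM:transfer}
For a $c$-quick protocol, $Q_{N}$ converges in norm to a function $Q$ with total sum $1$, and the following hold:
\begin{itemize}
\item[(i)] the marginal of $Q$ on a set $S$ depends only on the subgraph of $\Gamma$ induced by $S$ and on the programs of the processes in $S$;
\item[(ii)] if $S$ and $S'$ are disjoint and no edge of $\Gamma$ joins them, then the marginal on $S\cup S'$ is the product of the marginals on $S$ and $S'$;
\item[(iii)] if $Q(y)\neq0$, then $y$ is the output vector of a run in which every process halts;
\item[(iv)] the norm of $Q$ is at most $(34d)^{cn}$.
\end{itemize}
\end{thm}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

Note that in a single run information may travel across the whole of $\Gamma$. By (i) and (ii), none of it survives in the marginals of the signed sum.

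\section{Signed completion and maximal matchings}\label{SEC:matching}
Our main result is the following.

\begin{thm}\label{THM:main}
For every $\Delta\geq2$ there is a family of probability laws of locality $O(\log^{3}\Delta)$, one for each finite graph of maximum degree at most $\Delta$, under which the matching is maximal with probability one.
\end{thm}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

The proof has $O(\log\Delta)$ phases, each of which reduces by a constant factor a bound $D$ on the degrees among the unmatched vertices. The remaining results of this section provide one phase. They use the parameters
\begin{equation}\label{EQN:parameters}
\ell=\lfloor D/10\rfloor,\qquad T=\lceil 48\ln(34D^{4})\rceil,\qquad \lambda=\lfloor\eta\ell/T\rfloor,\qquad \Lambda=(34D^{4})^{144},
\end{equation}
where $\eta=(6e)^{-48}/144$. We fix an absolute constant $D_{0}$ such that $\lambda\geq1$ for all $D\geq D_{0}$, and we assume that $D_{0}\leq D\leq\Delta$. A \emph{bipartite instance} has marked sides $A$ and $B$ and maximum degree at most $D$.

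\begin{defn}
A matching \emph{serves} a vertex $a\in A$ if $a$ is matched or at least $\ell$ neighbours of $a$ are matched. It serves $A$ if it serves every vertex of $A$.
\end{defn}

We begin with the case where the degrees in $B$ are much smaller than those in $A$. Theorem~\ref{THM:transfer} requires a protocol in which no process waits for another. The obstacle is that all the neighbours of $a$ may have been claimed by processes that are not being scheduled. Then $a$ can neither take one of them nor count them as matched. We therefore allow any nearby process to settle a claim, as in obstruction-free transactional memory \citep{hlms}, and we use the ballots of \citet{lamport}, in the shared-memory form of \citet{gl}, to keep these decisions consistent. The protocol is set out in the proof of the next lemma.

\begin{lem}\label{LEM:tickets}
Consider bipartite instances in which every vertex of $A$ has degree exactly $2\ell$ and every vertex of $B$ has degree at most $\lambda$. There is a signed rule of locality $O(1)$ and norm at most $\Lambda^{|A|}$ that is supported on matchings serving $A$.
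\end{lem}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

Lemma~\ref{LEM:defective} splits a general instance into $O(\log^{2}D)$ instances of this kind.

\begin{lem}\label{LEM:completion}
Consider coloured bipartite instances in which every vertex of $A$ has degree at least $4\ell$. There is a signed rule of locality $O(\log^{2}\Delta)$ and norm at most $\Lambda^{|A|}$ that is supported on matchings serving $A$.
\end{lem}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

The norm costs only a factor polynomial in $D$ for each vertex of $A$. We can pay for it by applying the rule only to the vertices left unserved by $O(\log D)$ random proposals. To sum the resulting terms we use the following standard criterion for polymer models, proved by the induction of \citet{dobrushin}; see also \citet{ss}.

\begin{lem}\label{LEM:polymer}
Let a finite graph have closed neighbourhoods of size at most $d$, where $d\geq2$. Let $\varphi$ be a real function on its vertex sets such that $\varphi(\emptyset)=1$, and $\varphi(M\cup M')=\varphi(M)\varphi(M')$ whenever $M$ and $M'$ are disjoint and joined by no edge. If $|\varphi(M)|\leq(22d^{2})^{-|M|}$ for every $M$, then $\sum_{M}\varphi(M)>0$.
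\end{lem}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

\begin{thm}\label{THM:positive}
Consider coloured bipartite instances in which every vertex of $A$ has degree at least $5\ell$. There is a nonnegative rule of locality $O(\log^{2}\Delta)$ that is supported on matchings serving $A$.
\end{thm}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

\section{Applications}\label{SEC:applications}
\subsection{The locality of maximal matching}
\citet{kmw} proved a lower bound of $\Omega(\log\Delta/\log\log\Delta)$ rounds for maximal matching. \citet{gkm} observed that their bound extends to non-signaling laws, and \citet{lp} gave a proof. Theorem~\ref{THM:main} therefore has the following consequence.

\begin{cor}
In both the non-signaling model and the bounded-dependence model, the least locality with which maximal matching can be solved on all graphs of maximum degree $\Delta$ is $\Omega(\log\Delta/\log\log\Delta)$ and $O(\log^{3}\Delta)$.
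\end{cor}

On sufficiently large graphs, these models thus have an exponential advantage in $\Delta$ over classical algorithms. The matched vertices also give, with the same locality, a vertex cover that is always at most twice as large as a minimum one.

\subsection{Invariant matchings of infinite graphs}\label{SUB:infinite}
A process on a graph is \emph{$k$-dependent} if its restrictions to sets at distance greater than $k$ are independent. Since Theorem~\ref{THM:main} is uniform in the size of the graph and has no error probability, it passes to infinite graphs.

\begin{cor}\label{COR:infinite}
Every countable graph of maximum degree at most $\Delta$ has an $O(\log^{3}\Delta)$-dependent random maximal matching whose law is invariant under all automorphisms.
\end{cor}
\begin{proof} Given in Appendix~\ref{APP}. \end{proof}

This applies, for instance, to the $\Delta$-regular tree, and to $\mathbb{Z}^{k}$ with range $O(\log^{3}k)$ for $k\geq2$.

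\section{Discussion}\label{SEC:discussion}
The construction treats the two requirements on a local law separately. The marginal constraints follow from a cancellation that holds for every protocol, whereas nonnegativity follows from an estimate. Theorem~\ref{THM:transfer} does not refer to matchings, and it may be useful for other problems that have a quick protocol.

Three questions remain. The first is the correct exponent of $\log\Delta$. One factor in our bound counts the phases and the other two count the classes in Lemma~\ref{LEM:completion}; we have not optimized the constants. The second is whether maximal independent sets admit a similar bound. Lemma~\ref{LEM:tickets} needs many more available positions than competing processes, and an independent set may offer only one position for about $\Delta$ vertices. The third is the quantum question of \citet{fls}. By Theorem~\ref{THM:main}, a quantum lower bound for maximal matching of larger order than $\log^{3}\Delta$ has to use some property of quantum algorithms beyond (L1) and (L2).

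\appendix
\section{Proofs}\label{APP}

\subsection*{Proof of Lemma~\ref{LEM:compose}}
The bound on the norm is immediate. Let $y$ be the first output. Given $y$, the marginal of the second output on $S$ is a bounded function of the instance and of $y$ on $S^{+r'}$. We sum it against the marginal of $y$ on $S^{+r'}$, which is determined by the instance on $S^{+(r+r')}$. This gives (L1). If $S$ and $S'$ are at distance greater than $2(r+r')$, then, given $y$, the second marginal on $S\cup S'$ is a product of two functions. They depend on $y$ through two sets at distance greater than $2r$, so the sum over $y$ factorizes. This gives (L2).

\subsection*{Proof of Lemma~\ref{LEM:colour}}
Let $G^{2}$ join the vertices at distance at most $2$ in the instance; its degrees are at most $\Delta^{2}$. Orient its edges according to the order. Give the edge $u\to v$ the type $(i,j)$ if, in $G^{2}$, the vertex $v$ is the $i$th neighbour of $u$ and $u$ is the $j$th neighbour of $v$. The edges of one type partition the vertices into directed paths, some of which may be single vertices. Colour each path with an independent copy of $X_{1},X_{2},\ldots$, and give each vertex the vector of its $\Delta^{4}$ colours. This is a proper colouring of $G^{2}$.

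For each type, the marginal on $S$ is a product over the maximal subpaths contained in $S$, and each factor depends only on the length of the subpath. The edges of $G^{2}$ inside $S$, with their types, are determined by $S^{+2}$. Both (L1) and (L2) follow.

\subsection*{Proof of Lemma~\ref{LEM:defective}}
Suppose that the current colouring has at most $\delta^{-k}$ colours. Take a prime $q\in[k/\delta,2k/\delta]$ and assign to the colours distinct polynomials of degree at most $k$ over $\mathbb{F}_{q}$. Write $f_{v}$ for the polynomial of the colour of $v$. Distinct polynomials agree in at most $k$ points. Hence $v$ can choose $x$ so that the differently coloured neighbours $u$ with $f_{u}(x)=f_{v}(x)$ carry at most a fraction $k/q\leq\delta$ of its incident weight. Let the new colour of $v$ be $(x,f_{v}(x))$. This takes one round, leaves at most $(2k/\delta)^{2}$ colours, and raises the monochromatic fraction at each vertex by at most $\delta$.

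Put $\delta_{i}=\varepsilon2^{-i-1}$, $k_{1}=7$ and $k_{i+1}=2^{k_{i}-4}$. Since $\delta_{i}\leq1/4$,
\[
(2k_{i+1}/\delta_{i+1})^{2}=4^{k_{i}-2}\delta_{i}^{-2}\leq\delta_{i}^{-k_{i}}.
\]
There is $I=O(\log^{*}p)$ with $4^{k_{I}}\geq p$. Apply the step above with $(\delta_{i},k_{i})$ for $i=I,\ldots,1$. The fractions add up to less than $\varepsilon$, and at most $(14/\delta_{1})^{2}=(56/\varepsilon)^{2}$ colours remain.

\subsection*{Proof of Theorem~\ref{THM:transfer}}
\emph{Marginals.} Consider the sum (\ref{EQN:QN}) more generally with a prescribed number of steps for each process, and ignore the output of a process $v$. Let $x$ be the last step of $v$. Fix the schedule $B_{1},\ldots,B_{k}$ formed by all the other steps, and let the previous step of $v$ lie in $B_{j}$, with $j=0$ if there is none. The step $x$ can join a block $B_{i}$ with $i>j$, form a new block just before such a $B_{i}$, or form a new last block.

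For each $i$ the first two choices have opposite signs. They give the same reads at all the other steps, because the message posted at $x$, if any, is determined before $x$. So they cancel. The remaining choice does not change the sign, and no other step reads $x$. Hence $x$ can be deleted. Repeating this, we find that the marginal of $Q_{N}$ on $S$ equals the sum (\ref{EQN:QN}) for the system in which only the processes of $S$ run. This proves (i) for $Q_{N}$, and $S=\emptyset$ shows that the total sum is $1$.

\medskip\noindent\emph{Products.} Assign to the $nN$ steps real times that increase along each process. Every $N$-schedule with $k$ blocks corresponds to a relatively open cone of dimension $k$ of such assignments. Now prescribe a satisfiable family of comparisons ($<$, $=$ or $>$) between steps, and let $\rho$ be the rank of the equalities among them. The assignments that obey them form a relatively open convex cone of dimension $nN-\rho$, which is partitioned by the cones of the schedules that obey them. Euler's relation, that is, the additivity of $(-1)^{\dim}$ over such partitions, gives
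\begin{equation}\label{EQN:euler}
\sum_{\sigma\text{ obeying the comparisons}}\sgn(\sigma)=(-1)^{\rho}.
\end{equation}
Apply this to the system $S\cup S'$, prescribing an $N$-schedule $\sigma$ for $S$ and an $N$-schedule $\sigma'$ for $S'$. The right side is $\sgn(\sigma)\sgn(\sigma')$. If no edge joins $S$ and $S'$, then the two groups never read each other and have independent seeds. This proves (ii) for $Q_{N}$.

\medskip\noindent\emph{Patterns.} Fix the seeds. The \emph{pattern} of an $N$-schedule consists of its set of executed steps, together with the comparisons between executed steps of equal or adjacent processes. Any $N$-schedule that obeys these comparisons has the same pattern and the same outputs. Indeed, by induction on its blocks, each step of the pattern posts and reads the same messages as before, and so each process halts at the same point. By (\ref{EQN:euler}), the schedules with a given pattern $\pi$ have total sign $(-1)^{\rho(\pi)}$, where $\rho(\pi)$ is the rank of the equalities in $\pi$. Therefore
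\begin{equation}\label{EQN:patterns}
Q_{N}(y)=\sum_{\pi}(-1)^{\rho(\pi)}\,\pr(\text{some $N$-schedule has pattern $\pi$ and outputs $y$}).
\end{equation}

We claim that there are at most $(17d)^{s}$ patterns with $s$ steps. Every process executes its first step, so $s\geq n$. Realize the comparisons of $\pi$ by positive integer times with the least possible sum, and represent a step of $v$ at time $t$ by the point $(v,t)$. These $s$ points determine $\pi$. Call $(v,t)$ and $(u,t')$ adjacent if $u$ is equal or adjacent to $v$ and $|t-t'|\leq1$. Every connected component of our points contains a point at time $1$, for otherwise we could lower the whole component by one without changing any comparison. Thus a breadth-first search from the $n$ points $(v,0)$ finds all $s$ points. It inspects at most $3d$ positions around each of $n+s\leq2s$ points, and it is determined by the set of inspections that find a new point. So the number of patterns is at most $\binom{6ds}{s}\leq(6ed)^{s}\leq(17d)^{s}$.

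\medskip\noindent\emph{Convergence.} For each pattern $\pi$ with $s$ steps, fix a schedule that consists of exactly these steps and obeys $\pi$. If the seeds are such that $\pi$ occurs, then all the steps of this schedule are executed. Since the protocol is $c$-quick, the patterns with $s$ steps contribute to (\ref{EQN:patterns}) a function of norm at most
\[
(17d)^{s}(34d)^{cn-s}=2^{-s}(34d)^{cn}.
\]
When $N>s$, every process halts in such a pattern, and the contribution does not depend on $N$. Summing over $s\geq1$ gives the convergence, (iii) and (iv). Properties (i) and (ii) pass to the limit.

\subsection*{Proof of Lemma~\ref{LEM:tickets}}
The processes are the $n=|A|$ vertices of $A$, and $\Gamma$ joins those at distance at most $4$. We can take $d=D^{4}$. We call the vertices of $B$ \emph{sites}.

\medskip\noindent\emph{Tickets.} A process claims a neighbouring site by posting a \emph{ticket} at that site, and it is then the \emph{owner} of the ticket. The tickets of one owner are numbered in order of creation. A ticket is \emph{undecided} until some process posts a decision that it is \emph{won} or \emph{lost}. We show below that all decisions on one ticket agree.

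The \emph{predecessor} of a won ticket is the latest earlier ticket of the same owner that is not lost. A won ticket is \emph{final} if it has no predecessor, \emph{released} if its predecessor is won, and \emph{pending} if its predecessor is undecided. A ticket is \emph{dead} if it is lost or released. Final tickets stay final and dead tickets stay dead.

In the protocol, only processes that share a neighbouring site with an owner post messages about its tickets. Hence each of these processes reads all such messages, and knows the status of all the tickets of that owner at the time of the read.

\medskip\noindent\emph{The protocol.} A process $a$ makes a sequence of \emph{attempts}, each of three steps. At the start of an attempt it draws $T$ of its $2\ell$ sites, independently and uniformly. Each draw $b$ defines an \emph{action}, according to the last read of $a$, which is empty for the first attempt.
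\begin{itemize}
\item If there is a final ticket at $b$, the action is \emph{idle}.
\item If all the tickets at $b$ are dead, or there are none, the action is a \emph{creation}. Its \emph{target} is a new ticket of $a$ at $b$.
\item Otherwise the action is a \emph{help}. Take the first ticket at $b$ that is not dead, in the order of owners and numbers. If it is undecided, it is the target. If it is pending, its predecessor is the target, and we say that the action is \emph{redirected}.
\end{itemize}
Each action that is not idle has a \emph{ballot}, equal to one plus the largest ballot for its target in that last read, or to $1$ if there is none. These actions then run in parallel as follows. Different actions of one attempt are kept distinct, even if they have the same target.
\begin{enumerate}
\item Post the target and the ballot; for a creation this posts the new ticket. After the read, \emph{abort} if another action has posted a ballot at least as large for the same target. Otherwise take the value of the vote with the largest ballot for this target. If there is no such vote, take the value \emph{won} if the action is a creation and all other tickets at its site are dead, and the value \emph{lost} in all other cases.
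\item Unless aborted, post a \emph{vote} consisting of the target, the ballot and the value. After the read, apply the same abort test.
\item Unless aborted, post the value as a decision on the target.
\end{enumerate}
After the third read, $a$ halts if it owns a won ticket or at least $\ell$ of its sites have final tickets. Its output is the list of its own messages.

\medskip\noindent\emph{Decisions agree.} Fix a target. Two actions with the same ballot cannot both vote, because one whose first step is not earlier reads the other and aborts. Suppose that an action $\alpha$ with ballot $\beta$ decides the value $w$. We show by induction on $\beta'$ that every vote with ballot $\beta'>\beta$ has value $w$. The action $\alpha'$ that casts it took its first step after the second step of $\alpha$, or $\alpha$ would have aborted. So $\alpha'$ read the vote of $\alpha$. As $\alpha'$ did not abort, the largest ballot among the votes it read lies in $[\beta,\beta')$, and that vote has value $w$. Since every decision is preceded by a vote, all decisions agree.

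\medskip\noindent\emph{The matching.} Suppose that every process has halted. Match each owner of a won ticket to the site of its earliest won ticket. Such a ticket is never dead. Moreover, the value \emph{won} can originate only from the creation of the ticket, which then found all other tickets at the site dead. If two of the chosen tickets had the same site, the creator of one that was posted no earlier than the other would have read the other and found it dead. This is impossible, so we obtain a matching. A final ticket is the earliest won ticket of its owner, so its site is matched. By the halting rule, the matching serves $A$.

The partner of a vertex is determined by the outputs within distance $3$, and each program depends on a ball of bounded radius. By Theorem~\ref{THM:transfer} and Lemma~\ref{LEM:compose}, it remains to show that the protocol is $144$-quick.

\medskip\noindent\emph{Counting the actions.} Fix a schedule with $s$ steps. We may assume $s\geq144n$, since otherwise there is nothing to prove. Let $m$ be $T$ times the number of attempts whose first step is scheduled, so that
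\begin{equation}\label{EQN:m}
m\geq Ts/3\geq48Tn.
\end{equation}
The run is determined by $m$ draws, which have $(2\ell)^{m}$ equally likely outcomes. Let $\mathcal{E}$ be the event that all the steps are executed.

The steps of an action are the scheduled steps of its attempt. An action is \emph{inner} if its attempt is not the last scheduled attempt of its process; at most $Tn$ actions are not inner. The \emph{window} of an inner action consists of the blocks after the end of the previous attempt, up to and including the block of its own third step. For a first attempt the window starts with the first block. Windows depend only on the schedule.

For each decided ticket, \emph{designate} one of the actions that post the decision first. On $\mathcal{E}$, let $I$ be the number of idle actions, $F_{1}$ the number of inner creations, and $F_{2}$ the number of inner helps that are not designated. There are at most $Tn+F_{1}$ creations, at most as many designated helps, and at most $Tn+F_{2}$ other helps. By (\ref{EQN:m}),
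\[
m-I\leq3Tn+2F_{1}+F_{2}\leq m/16+2F_{1}+F_{2}.
\]
Thus on $\mathcal{E}$ we have $I>3m/4$, or $F_{1}\geq m/16$, or $F_{2}\geq m/16$.

Reveal the draws in the order of the reads that precede their attempts, starting with the first attempts. A process that has not halted saw final tickets at fewer than half of its sites. So, given the earlier draws, an action is executed and idle with probability at most $1/2$. The Azuma--Hoeffding inequality gives
\begin{equation}\label{EQN:idle}
\pr(\mathcal{E},\ I>3m/4)\leq e^{-m/8}.
\end{equation}

\medskip\noindent\emph{Collisions.} The following two statements hold on $\mathcal{E}$.
\begin{itemize}
\item[(a)] For every inner creation $\alpha$, another action that drew the same site has a step in the window of $\alpha$.
\item[(b)] For every inner help $\alpha$ that is not designated, another action with the same target has a step in the window of $\alpha$.
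\end{itemize}
For (a), the process $a$ of $\alpha$ does not halt after this attempt, so it owns no won ticket throughout the window. Hence no action is redirected to a ticket of $a$ in that time. If (a) failed, no other action would post a ballot for the new ticket in the window, and all other tickets at the site would be dead. Then $\alpha$ would decide \emph{won} and $a$ would halt, a contradiction. For (b), the target was undecided when the window began, and the ballot of $\alpha$ exceeds all those posted for it until then. If (b) failed, $\alpha$ would not abort and would be the only first action to post a decision, so it would be designated.

Put $f=\lceil m/48\rceil$, and suppose that $\mathcal{E}$ holds and $F_{i}\geq m/16$, for $i=1$ or $i=2$. Let each action counted by $F_{i}$ point to an action supplied by (a) or (b). A loopless directed graph with out-degrees at most one is $3$-colourable. So there is a set $X$ of $f$ actions counted by $F_{i}$ that all point outside $X$. We record $X$, the draws outside $X$, and for every action one of three marks: not designated, designated with value \emph{won}, or designated with value \emph{lost}. There are at most $6^{m}(2\ell)^{m-f}$ records. We claim that the record determines sets of sites $H_{\alpha}$, for $\alpha\in X$, such that the draw of $\alpha$ lies in $H_{\alpha}$ and
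\begin{equation}\label{EQN:H}
\sum_{\alpha\in X}|H_{\alpha}|\leq6\lambda Tm.
\end{equation}

To see this, we attach at most two sites to each action outside $X$. If $i=1$, we attach its draw. If $i=2$, the actions in $X$ create no tickets and are not designated. Going through the schedule in order, we can therefore recover from the record every ticket, the time and value of its first decision, and the target of every action outside $X$. To an action with target $\tau$ we attach the site of $\tau$, and the site of the first later ticket of the same owner that is never decided to be lost, if there is one. Every action with target $\tau$ drew one of these two sites. Indeed, if it was redirected by a won ticket, then all the tickets between $\tau$ and that one were lost.

Let $H_{\alpha}$ consist of the sites of the process of $\alpha$ that are attached to some action outside $X$ with a step in the window of $\alpha$. It contains the draw of $\alpha$, by (a) or (b). There are at most $m$ actions outside $X$, each with at most three steps and two attached sites. Each site belongs to at most $\lambda$ processes, and a given step lies in the windows of at most $T$ actions of each process. This proves (\ref{EQN:H}).

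By the inequality of arithmetic and geometric means, each record arises from at most $(6\lambda Tm/f)^{f}$ outcomes. Since $\lambda T\leq\eta\ell$ and $m\leq48f$,
\begin{equation}\label{EQN:collisions}
\pr(\mathcal{E},\ F_{i}\geq m/16)\leq6^{m}\left(\frac{3\lambda Tm}{\ell f}\right)^{f}\leq6^{m}(144\eta)^{f}=6^{m}(6e)^{-48f}\leq e^{-m}.
\end{equation}
Finally, (\ref{EQN:parameters}), (\ref{EQN:m}), (\ref{EQN:idle}) and (\ref{EQN:collisions}) give
\[
\pr(\mathcal{E})\leq3e^{-m/8}\leq3e^{-Ts/24}\leq3(34d)^{-2s}\leq(34d)^{-s},
\]
so the protocol is $144$-quick.

\subsection*{Proof of Lemma~\ref{LEM:completion}}
Join two vertices of $A$ if they have a common neighbour, and let the weight of the edge be the number of common neighbours. The given colouring is proper on this graph, and the total weight at a vertex is at most $D^{2}$. Apply Lemma~\ref{LEM:defective} with $\varepsilon=\lambda\ell/D^{2}$. Since $1/\varepsilon=O(\log D)$, this takes $O(\log^{*}\Delta)$ rounds and gives $O(\log^{2}D)$ classes.

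Call $b\in B$ \emph{crowded} for a class if it has more than $\lambda$ neighbours in that class. A neighbour of $a$ that is crowded for the class of $a$ contributes at least $\lambda$ to the weight at $a$ inside the class. This weight is at most $\lambda\ell$, so $a$ has at most $\ell$ such neighbours.

Start from the empty matching and treat the classes in turn. A member of the current class that is not yet served is unmatched and has fewer than $\ell$ matched neighbours. It therefore has at least $2\ell$ neighbours that are neither matched nor crowded. Keep its edges to the first $2\ell$ of them, apply Lemma~\ref{LEM:tickets} to the subgraph formed by all the kept edges, and add the resulting matching. Served vertices remain served, so in the end the matching serves $A$. Each vertex of $A$ takes part at most once, and Lemma~\ref{LEM:compose} gives the bounds on the locality and the norm.

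\subsection*{Proof of Lemma~\ref{LEM:polymer}}
Put $Z(S)=\sum_{M\subseteq S}\varphi(M)$, so that $Z(\emptyset)=1$. We prove by induction on $|S|$ that $Z(S)\geq(1-1/d)Z(S\setminus\{v\})>0$ for all $v\in S$. Splitting off the component of $v$ in $M$ gives
\[
Z(S)=Z(S\setminus\{v\})+\sum_{C}\varphi(C)\,Z(S\setminus C^{+1}),
\]
where $C$ ranges over the connected subsets of $S$ that contain $v$. By induction,
\[
0<Z(S\setminus C^{+1})\leq(1-1/d)^{-d|C|}Z(S\setminus\{v\})\leq4^{|C|}Z(S\setminus\{v\}).
\]
A breadth-first search from $v$ shows that there are at most $\binom{dj}{j-1}\leq(ed)^{j}$ sets $C$ of size $j$. Since $4e<11$, the absolute value of the sum over $C$ is at most $Z(S\setminus\{v\})\sum_{j\geq1}(2d)^{-j}\leq Z(S\setminus\{v\})/d$.

\subsection*{Proof of Theorem~\ref{THM:positive}}
Since $\ell/D\geq1/20$, we can choose $R=O(\log D)$ so that $\theta=D(1-\ell/D)^{R-1}$ satisfies
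\begin{equation}\label{EQN:theta}
\theta\Lambda\leq(22D^{8})^{-1}.
\end{equation}

\medskip\noindent\emph{The rule.} At each time $t=1,\ldots,R$, every $a\in A$ draws a uniform number $i\in\{1,\ldots,D\}$. If $a$ is unmatched and has an $i$th neighbour, it proposes to that neighbour. Every unmatched vertex of $B$ that receives proposals accepts the proposer that comes first in the order. The result is a \emph{history} $h$, that is, a matching with a time in $\{1,\ldots,R\}$ on each edge. Write $W(h)$ for its probability.

Let $F(h)$ be the set of vertices of $A$ not served by $h$, and let $G_{h}$ be the subgraph induced by $F(h)$ and the unmatched neighbours of $F(h)$. Every vertex of $F(h)$ has degree at least $4\ell$ in $G_{h}$. Apply Lemma~\ref{LEM:completion} to $G_{h}$. Let $K_{h}(M)$ be the weight it gives to the edge set $M$, with $K_{h}(M)=0$ if $M$ is not a matching of $G_{h}$. Output the edges of $h$ and $M$, without times. By Lemma~\ref{LEM:compose} this is a signed rule of locality $O(\log^{2}\Delta)$, and it is supported on matchings serving $A$. We show that it is nonnegative.

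Associate with $(h,M)$ the history $g$ obtained by adding the edges of $M$ to $h$ with time $1$. Let $E_{g}$ be the set of edges of $g$ with time $1$. It suffices to prove, for every history $g$ that serves $A$, that
\begin{equation}\label{EQN:goal}
\sum_{M\subseteq E_{g}}W(g-M)\,K_{g-M}(M)\geq0.
\end{equation}

\medskip\noindent\emph{The weight of a history.} Let $t_{h}(v)$ be the time at which $v$ is matched in $h$, or $\infty$ if it is unmatched. Call a neighbour $b$ of $a$ \emph{available} to $a$ at time $t$ if $t_{h}(b)>t$, or if $t_{h}(b)=t$ and the partner of $b$ comes after $a$ in the order. Let $o_{a,t}(h)$ be the number of these neighbours. By induction on time, the history equals $h$ if and only if every $a$ avoids its available neighbours at all times $t<t_{h}(a)$ and, if it is matched in $h$, draws its partner at time $t_{h}(a)$. Hence
\begin{equation}\label{EQN:W}
W(h)=\prod_{a\in A}W_{a}(h),\qquad
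W_{a}(h)=D^{-1(t_{h}(a)<\infty)}\prod_{t\leq R,\ t<t_{h}(a)}\left(1-\frac{o_{a,t}(h)}{D}\right),
\end{equation}
where $1(\cdot)$ is the indicator function.

\medskip\noindent\emph{Each term is small.} Let $h=g-M$ with $K_{h}(M)\neq0$. Then the endpoints of $M$ in $A$ lie in $F(h)$, so $|M|\leq|F(h)|$, and $M$ serves $F(h)$ in $G_{h}$. We compare $W_{a}(h)$ with $W_{a}(g)$ in three cases.
\begin{itemize}
\item If $a\notin F(h)$, then $t_{h}(a)=t_{g}(a)$ and $o_{a,t}(h)\geq o_{a,t}(g)$ for all $t$. Thus $W_{a}(h)\leq W_{a}(g)$.
\item If $a\in F(h)$ is not covered by $M$, then $M$ covers at least $\ell$ of its neighbours. So $o_{a,1}(h)\geq o_{a,1}(g)$, and $o_{a,t}(h)\geq o_{a,t}(g)+\ell$ for $t\geq2$. Thus $W_{a}(h)\leq(1-\ell/D)^{R-1}W_{a}(g)\leq\theta W_{a}(g)$.
\item If $a\in F(h)$ is covered by $M$, then $W_{a}(g)=1/D$ and $o_{a,t}(h)\geq\ell$ for all $t$. Thus $W_{a}(h)\leq(1-\ell/D)^{R}\leq\theta W_{a}(g)$.
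\end{itemize}
Together with $|K_{h}(M)|\leq\Lambda^{|F(h)|}$ and (\ref{EQN:theta}), this gives, for every $M\subseteq E_{g}$,
\begin{equation}\label{EQN:small}
|W(g-M)\,K_{g-M}(M)|\leq(22D^{8})^{-|M|}\,W(g).
\end{equation}
If $W(g)=0$, then (\ref{EQN:goal}) follows. Otherwise put $\varphi(M)=W(g-M)K_{g-M}(M)/W(g)$. Since $g$ serves $A$, we have $\varphi(\emptyset)=1$.

\medskip\noindent\emph{The terms factorize.} Join two edges of $E_{g}$ if their endpoints in $B$ are at distance at most $4$. The closed neighbourhoods of this graph have at most $D^{4}$ elements. Let $M=M_{1}\cup M_{2}$, where $M_{1}$ and $M_{2}$ are disjoint and not joined, and let $U_{i}\subseteq A$ be the set of neighbours of the endpoints of $M_{i}$ in $B$. The sets $U_{1}$ and $U_{2}$ are disjoint and have no common neighbour, and $U_{i}$ contains the endpoints of $M_{i}$ in $A$.

The factor $W_{a}(g-M)$, the set of unmatched neighbours of $a$ in $g-M$, and whether $g-M$ serves $a$, depend only on the edges of $M$ whose endpoint in $B$ is adjacent to $a$. By (\ref{EQN:W}), the ratio $W(g-M)/W(g)$ is therefore the product of the corresponding ratios for $M_{1}$ and $M_{2}$. Moreover $F(g-M_{i})\subseteq U_{i}$, because $g$ serves $A$, and $G_{g-M}$ is the disjoint union of $G_{g-M_{1}}$ and $G_{g-M_{2}}$. No edge of $M_{1}$ lies in the second graph, and no edge of $M_{2}$ lies in the first. The rule of Lemma~\ref{LEM:completion} is a product over a disjoint union, so
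\[
K_{g-M}(M)=K_{g-M_{1}}(M_{1})\,K_{g-M_{2}}(M_{2}).
\]
Thus $\varphi(M)=\varphi(M_{1})\varphi(M_{2})$. By (\ref{EQN:small}), Lemma~\ref{LEM:polymer} applies with $d=D^{4}$ and gives (\ref{EQN:goal}).

\subsection*{Proof of Theorem~\ref{THM:main}}
Fix an order on the vertices and apply Lemma~\ref{LEM:colour}. Every subgraph is then a coloured instance. The \emph{residual graph} is the subgraph induced by the unmatched vertices. Initially its degrees are at most $D=\Delta$.

Suppose that the residual degrees are at most $D$, where $D\geq D_{0}$. Apply Lemma~\ref{LEM:defective} to the residual graph, with unit weights and $\varepsilon=1/8$, and treat the $O(1)$ classes in turn. For the current class, let $B$ be the set of unmatched vertices in the other classes, and let $A$ be the set of unmatched vertices of the current class with at least $5\ell$ neighbours in $B$. Apply Theorem~\ref{THM:positive} to the edges between $A$ and $B$, and add the resulting matching.

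Consider a vertex that is still unmatched after all the classes. If it belonged to $A$ when its class was treated, it has lost at least $\ell$ residual neighbours. Otherwise its residual degree is less than $5\ell+D/8\leq D-\ell$. So we can replace $D$ by $D-\ell\leq19D/20$. After $O(\log\Delta)$ such phases, each of locality $O(\log^{2}\Delta)$, all residual degrees are below $D_{0}$.

Now apply Lemma~\ref{LEM:defective} to the square of the residual graph, with unit weights and $\varepsilon=D_{0}^{-2}$. The degrees of this square are below $D_{0}^{2}$, so we obtain a proper colouring of it with $O(1)$ colours. For each colour in turn, every unmatched vertex of that colour is matched to its first unmatched neighbour, if it has one. These choices do not conflict, and the final matching is maximal. By Lemma~\ref{LEM:compose} we have constructed a nonnegative rule of locality $O(\log^{3}\Delta)$. Let $r$ be this locality plus one, which suffices to convert the name of a partner into the partner itself.

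Finally, choose the order uniformly at random. The induced order on $S^{+r}$ is uniform, so (L1) holds for isomorphisms of unordered graphs. If $S$ and $S'$ are at distance greater than $2r$, then $S^{+r}$ and $S'^{+r}$ are disjoint and their induced orders are independent. Hence (L2) is also preserved.

\subsection*{Proof of Corollary~\ref{COR:infinite}}
Let $r$ be the locality in Theorem~\ref{THM:main}. For a finite set $S$, define the law of $Y_{S}$ as its marginal law in any finite induced subgraph that contains $S^{+r}$. By (L1) this does not depend on the subgraph, and the resulting laws are consistent and invariant under automorphisms. Kolmogorov's theorem gives an invariant process on the whole graph. Being a maximal matching is a countable family of conditions on pairs of adjacent vertices, and each holds almost surely. By (L2), finite sets at distance greater than $2r$ are independent, and therefore so are arbitrary such sets.

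\end{document}
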